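\documentclass[a4paper,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem-non}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\dB}{\widehat{B}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Pf}{Pf}
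\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Db}{D^b}

\title[Manifolds of Kummer type as moduli spaces]{Hyperk\"ahler manifolds of Kummer type as moduli spaces of stable bundles on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{stable bundles, moduli spaces, generalized Kummer varieties, abelian fourfolds of Weil type}

\begin{document}

\begin{abstract}
We prove that every hyperk\"ahler manifold $X$ of Kummer type, projective or not, is the Albanese fiber of a moduli space of stable twisted vector bundles on a four-dimensional complex torus isogenous to the intermediate Jacobian of $X$. The whole moduli space is smooth, compact and connected, and its $L^2$ metric recovers the Ricci-flat metric of $X$ in any K\"ahler class outside a locally finite set of walls. This extends the construction of Mukai and Yoshioka to the entire deformation class. It also gives locally complete families of Kummer type, of every dimension and polarization type, from abelian fourfolds of Weil type.
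\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Background}

A hyperk\"ahler manifold is of \emph{Kummer type} if it is a deformation of one of Beauville's generalized Kummer varieties $K_n(A)$, $n\geqslant 2$ \cite{beau}. By work of Mukai and Yoshioka \cite{muk84,yosh}, such manifolds occur as Albanese fibers of moduli spaces of stable sheaves on abelian surfaces. This description is the source of many results about them. For instance, Reede and Zhang \cite{rz} start from a moduli space that consists entirely of slope stable bundles, and use its universal family to find stable bundles on $K_n(A)$ and components of their moduli spaces.

The general manifold of Kummer type does not arise from a surface: polarized abelian surfaces have three moduli, while polarized manifolds of Kummer type have four. O'Grady \cite{og-tori} found a candidate to replace the surface. He showed that the intermediate Jacobians $J^3(X)$ of polarized manifolds of Kummer type form complete families of abelian fourfolds of Weil type, and suggested that locally complete families of Kummer type could be built from these fourfolds. Markman \cite{mar-mon} studied the corresponding five-dimensional family of tori. By deforming a reflexive sheaf over it, he proved that the Weil classes of these fourfolds are algebraic.

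Some locally complete families have since been obtained by other means. Bayer, Perry, Pertusi and Zhao use Bridgeland stable objects on noncommutative abelian surfaces (see the account in \cite{pertusi}), and Giovenzana, Rojas and Song \cite{grs} construct a family of fourfolds by projective geometry. Moduli spaces of bundles on fourfolds of $K3^{[2]}$ type have been used by Bottini \cite{bottini} to obtain manifolds of type OG10, and by O'Grady \cite{og-bundles} to obtain all projective manifolds of type $K3^{[a^2+1]}$. In those works the hyperk\"ahler manifold is one irreducible component of the moduli space, or the normalization of one.

\subsection*{Main results}

We show that the theorem of Mukai and Yoshioka holds on the whole Kummer deformation class once the surface is replaced by a torus isogenous to $J^3(X)$. Stability always means slope stability. Bundles are twisted by the Brauer class associated to the rational class $c_1/\rk$; see \S\ref{sec:notations}.

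\begin{theorem-non}[Theorem \ref{thm:main}]
Let $X$ be a hyperk\"ahler manifold of Kummer type of dimension $2n\geqslant4$. There exist a complex torus $T$ isogenous to $J^3(X)$, a class $\bu\in H^{\mathrm{ev}}(T,\QQ)$ of rank $2(n+1)(2n+1)$, and an embedding of Hodge structures $\iota\colon H^2(X,\QQ)\to H^2(T,\QQ)$ taking K\"ahler classes to K\"ahler classes, such that the following holds for every K\"ahler class $\omega$ on $X$ outside a locally finite union of hyperplanes.
\begin{enumerate}
\item The moduli space $\cM$ of all $\iota(\omega)$-stable twisted vector bundles on $T$ with Chern character $\bu$ is smooth, compact and connected, of dimension $2n+8$.
\item The Albanese map of $\cM$ is a holomorphic fiber bundle with fiber $X$.
\item Up to a constant factor, the $L^2$ metric of $\cM$ restricts to the Ricci-flat metric of $X$ in the class $\omega$.
\end{enumerate}
If $X$ is projective, then $T$ is an abelian fourfold of Weil type and $\omega$ can be chosen ample.
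\end{theorem-non}

The manifold $X$ is recovered up to isomorphism, so each bimeromorphic model occurs. The topological data depend only on $n$, and we obtain locally complete families for every type of polarization (Corollary \ref{cor:families}). The description is modular; it does not provide projective equations.

\subsection*{Sketch of proof}

The argument has three parts.

\textsc{Step 1.} We choose a compact moduli space $N$ of stable twisted bundles $E$ on a two-dimensional torus $A$. We then find an isogeny $B\to A$ under which $\ch(E)$ becomes proportional, up to a twist, to the Chern character of the ideal sheaf $F$ of a point. A partial Fourier--Mukai transform turns $F\boxtimes E$ into a stable vector bundle on a four-dimensional torus, whose discriminant is invariant under $\mathrm{Spin}(3,4)$. (See Proposition \ref{prop:stable}.)

The idea of transforming an external product, the family of tori and the invariant class are due to Markman \cite{mar-mon,mar-sec}. What we add is the use of two different surfaces and two different Mukai squares. This makes every transform locally free, and the factor $F$ contributes only a torus to the moduli space.

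\textsc{Step 2.} We show that every stable bundle with this Chern character is such a transform. For this we take $A$ to have no curves. The inverse transform of a bundle then gives a map from the complement of a finite set in $B$ to $N$, and a curvature argument shows that the map is constant. As in \cite{rz}, a comparison of extension groups identifies the moduli space. (See Proposition \ref{prop:all} and Theorem \ref{thm:special}.)

\textsc{Step 3.} We move the torus and the moduli space together along twistor lines, using Verbitsky's theory \cite{verb} in the manner of \cite{og-bundles}. The Torelli theorem identifies the Albanese fiber with $X$. (See Proposition \ref{prop:transport} and Theorem \ref{thm:main}.)

\subsection*{Structure of text}
Section 1 determines the moduli space on one torus. Section 2 deforms it and proves the main theorem. We work in the complex analytic category.

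\section{Bundles on a Special Torus}

\subsection{Notations}\label{sec:notations}

Real cohomology classes on a torus are identified with translation invariant forms. Let $Y$ be a complex torus and $b\in H^2(Y,\QQ)$. A \emph{$b$-twisted vector bundle} is a smooth complex vector bundle with an operator $\bar\partial$ satisfying $\bar\partial^2=-2\pi i\,b^{0,2}\id$. These are the locally free objects among the coherent sheaves twisted by the Brauer class of $b$, whose bounded derived category we denote by $\Db(Y,b)$. Adding a $(1,1)$-class to $b$ does not change this category. Twists add under tensor products, and a line bundle with a unitary connection of curvature $-2\pi i\,c$, with $c$ translation invariant, is a $c$-twisted line bundle.

The Chern character of a twisted bundle is that of the underlying smooth bundle. It extends to $\Db(Y,b)$, and $e^{-b}\ch$ is a Hodge class. The \emph{discriminant} is $\Delta=c_1^2-2\rk\cdot\ch_2$. On an isogenous cover where $b$ is integral, twisted sheaves become ordinary sheaves with a finite group action. Hence Riemann--Roch, the Bogomolov inequality \cite{bs} and the Kobayashi--Hitchin correspondence \cite{lt} hold for them; see also \cite{perego}.

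We use the following known results. Parts (1) and (2) are due to Verbitsky \cite[\S\S 2, 6, 8, 11]{verb}. Part (3) is the fiber integral formula for the $L^2$ form; see \cite{bisch} and \cite[\S\S5.2, 6.5]{dk}.

\begin{theorem}\label{thm:verb}
Let $Y$ be a torus of complex dimension $d$ with a flat hyperk\"ahler metric. Fix a Chern character whose discriminant is invariant under the group $\SU(2)$ of unit quaternions, and put $b=c_1/\rk$. For an induced complex structure $I$ with K\"ahler form $\omega_I$, let $M_I$ be the moduli space of $\omega_I$-stable $b$-twisted vector bundles with this Chern character.
\begin{enumerate}
\item As a topological space, $M_I$ is the space of gauge classes of irreducible unitary connections whose curvature $R$ makes $R+2\pi i\,b\id$ invariant under $\SU(2)$. This space, and the dimension of the Zariski tangent space at each point, are independent of $I$.
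\item If one $M_I$ is smooth, then all are. They are then the induced complex structures of the $L^2$ metric, which is hyperk\"ahler.
\item In this case the K\"ahler class of $M_I$ is the sum of a class pulled back by the determinant from the twisted Picard torus and a positive multiple of $\int_Y\Delta(\cV)\,\omega_I^{d-1}$. Here $\Delta(\cV)$ is the second Chern class of the universal endomorphism bundle on $Y\times M_I$, and the multiple does not depend on $I$.
\end{enumerate}
\end{theorem}

The smoothness assertion in (2) follows from (1), since an analytic space is smooth where its dimension equals its embedding dimension.

Harmonic $1$-forms on a compact manifold with a hyperk\"ahler metric are parallel. Its Albanese map is therefore a fiber bundle which, as a map of real manifolds, is the same for all induced complex structures. The fibers are hyperk\"ahler submanifolds.

\subsection{Stable bundles on a surface}

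Fix $n\geqslant2$ and an abelian surface $A_0$ with $\NS(A_0)=\ZZ H$, where $H$ is ample and $H^2=4$. Put
\[
l=2n+1,\qquad r=(n+1)l,\qquad h=H/l,\qquad v=(r,(n+1)H,1).
\]
The Mukai square of $v$ is $4(n+1)^2-2r=2n+2$. Let $A$ be a very general member of the twistor family of $(A_0,H)$. A class in $\NS(A)$ is $\SU(2)$-invariant, so it lies in $\NS(A_0)\cap H^\perp=0$. Thus $\NS(A)=0$, and $A$ contains no curves. Every $h$-twisted sheaf on $A$ has $c_1=\rk\cdot h$, so every torsion free one is semistable.

\begin{lemma}\label{lem:surface}
Let $E$ be a semistable torsion free $h$-twisted sheaf on $A_0$ or $A$ with $\ch(E)=(r,(n+1)H,s)$ and $s\geqslant1$. Then $s=1$, and $E$ is stable and locally free. On $A$ it has no nonzero subsheaf of smaller rank.
\end{lemma}

\begin{proof}
Each torsion free Jordan--H\"older factor of $E$ has $c_1/\rk=h$. As $H$ is primitive, its Chern character is $(jl,jH,s')$ with integers $s'$ and $1\leqslant j\leqslant n+1$. The Bogomolov inequality reads $s'\leqslant 2j/(2n+1)$. Hence $s'\leqslant0$ if $j\leqslant n$, and $s'\leqslant1$ if $j=n+1$. Since $s\geqslant1$, there is only one factor, and $s=1$. The same bound applied to $E^{\vee\vee}$ gives $E=E^{\vee\vee}$. On $A$ all subsheaves have the same slope, which gives the last statement.
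\end{proof}

On $A_0$ the twist is trivial, so the Gieseker moduli space $M_H(v)$ consists of stable vector bundles. By \cite[Theorems 0.1, 0.2]{yosh} it is smooth, projective and connected of dimension $2n+4$, and its Albanese fibers are of Kummer type of dimension $2n$. Let $N$ be the moduli space of stable $h$-twisted bundles on $A$ with Chern character $v$. By Theorem \ref{thm:verb}, $N$ is a compact connected K\"ahler manifold of dimension $2n+4$, again with Albanese fibers of Kummer type of dimension $2n$.

Choose a symplectic basis of $H_1(A,\ZZ)$ with $H(e_1,f_1)=1$ and $H(e_2,f_2)=2$. The sublattice spanned by $e_1,rf_1,e_2,lf_2$ defines an isogeny $q\colon B\to A$ of degree $rl$, and $q^*h$ is integral. Let $x_1,\dots,x_4$ be an oriented basis of $H^1(B,\ZZ)$. Define $a_i\in H^1(A,\QQ)$ by $q^*a_i=x_i$, and put $\alpha=a_1a_2a_3a_4$. Since $\int_A\alpha=1/(rl)$ and $ve^{-h}=(r,0,-1/l)$, we have
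\begin{equation}\label{eqn:chE}
\ch(E)=re^h(1-\alpha)\qquad\text{for } [E]\in N.
\end{equation}
Let $L$ be a $q^*h$-twisted line bundle on $B$ with curvature $-2\pi i\,q^*h$. Then $E_B=q^*E\otimes L^{-1}$ is an untwisted polystable bundle with Chern character $r(1,0,-1)$.

\begin{lemma}\label{lem:nahm}
For every $P\in\dB$ we have $H^0(E_B\otimes P)=H^2(E_B\otimes P)=0$. The Fourier--Mukai transform of $E_B\otimes P$ is a polystable bundle on $\dB$, placed in degree one, and this bundle has Chern character $r(1,0,-1)$.
\end{lemma}

\begin{proof}
The sum of the rank one summands of the polystable bundle $q^*E$ is invariant under the deck group. It descends to a summand of $E$ with zero discriminant. Since $E$ is stable and $\Delta(E)\neq0$, this summand is zero, which gives the vanishing. The Fourier--Mukai transform of an anti-self-dual connection without flat factors is anti-self-dual \cite[\S3.2]{dk}, so the transform is polystable. Its Chern character is given by Riemann--Roch.
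\end{proof}

\subsection{A family of tori}

Let $\sT$ be the \emph{real} torus underlying $A\times\dB$. Let $y_1,\dots,y_4$ be the basis of $H^1(\dB,\ZZ)$ for which the Poincar\'e bundle $\cP$ has class $\sum x_iy_i$. Write $h=\sum_{i<j}h_{ij}a_ia_j$, where $(h_{ij})$ is a skew integral matrix, and set
\[
z_i=y_i+\sum_jh_{ij}a_j,\qquad \eta=\sum_ia_iz_i,\qquad\zeta=z_1z_2z_3z_4,\qquad \Omega=\alpha+\zeta-\tfrac14\eta^2.
\]
For each even permutation $(i,j,k,m)$ of $(1,2,3,4)$ put $w_{ij}=a_ia_j+z_kz_m$. Extend $a_ia_j\mapsto w_{ij}$ to a linear map $\gamma\mapsto w_\gamma$ on $H^2(A,\RR)$, and define
\[
W=\{w_\gamma+t\eta\mid\gamma\in H^2(A,\QQ),\ t\in\QQ\}\subset H^2(\sT,\QQ).
\]
We give $W$ the form of signature $(3,4)$ for which $w_\gamma+t\eta$ has square $\int_Bq^*\gamma^2-2t^2$.

Let $\gamma_1,\gamma_2,\gamma_3$ be the three K\"ahler forms of the flat metric on $A$, with $\gamma_2+i\gamma_3$ holomorphic. By a \emph{triple} we mean three orthogonal vectors in $W_\RR$ of equal positive square, in the same connected component of such frames as $(w_{\gamma_1},w_{\gamma_2},w_{\gamma_3})$. The next lemma describes Markman's family of tori in these coordinates. Up to normalization, $\Omega$ is his Cayley class \cite{mar-mon}.

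\begin{lemma}\label{lem:spin}
Let $G$ be the identity component of $\mathrm{Spin}(W_\RR)$.
\begin{enumerate}
\item The space $H^1(\sT,\QQ)$ is a spin representation of $\mathfrak{so}(W)$. The induced action of $G$ on $H^2(\sT,\RR)$ restricts to the standard action on $W_\RR$.
\item The class $\Omega$ is $G$-invariant. There is a rational number $c>0$ such that for all $w,w'\in W_\RR$,
\begin{equation}\label{eqn:fujiki}
w^3=2(w,w)\,\Omega w,\qquad \int_\sT\Omega ww'=c\,(w,w').
\end{equation}
\item Every triple consists of the K\"ahler forms of a flat hyperk\"ahler metric on $\sT$, and $\Omega$ is $\SU(2)$-invariant for this metric.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the symmetric form $g=\sum(a_i\otimes z_i+z_i\otimes a_i)$ to turn $w=w_\gamma+t\eta$ into a $g$-skew endomorphism of $H_1(\sT,\RR)$:
\[
J_w=\begin{pmatrix}-t&\widehat\gamma\\ \gamma&t\end{pmatrix}.
\]
Here $\gamma$ and $\widehat\gamma$ are the skew matrices of the $a$-part and the $z$-part of $w_\gamma$. We have $\gamma\widehat\gamma=\widehat\gamma\gamma=-\Pf(\gamma)\id$, so $J_w^2=-\frac12(w,w)\id$. Thus $H_1(\sT,\QQ)$ is a Clifford module. The group $G$ preserves $g$ and conjugates the $J_w$ by the standard action. This proves (1).

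Expanding the products gives
\begin{equation}\label{eqn:dual}
6\Omega=2(w_{12}w_{34}+w_{13}w_{42}+w_{14}w_{23})-\tfrac12\eta^2.
\end{equation}
So $6\Omega$ is the image of the dual quadratic form in $\mathrm{Sym}^2W$, and is invariant. For $w=w'=\eta$ the identities \eqref{eqn:fujiki} hold with $c=3\int\alpha\zeta$, because $\Omega\eta=-\eta^3/4$ and $\eta^4=24\alpha\zeta$. They follow in general since $G\cdot\RR\eta$ contains an open subset of $W_\RR$.

The definitions of $w_\gamma$ and $\eta$ are invariant under $\mathrm{SL}_4(\RR)$, acting on the $a_i$ and dually on the $z_i$. After such a change of coordinates and a rescaling, the $\gamma_i$ are the standard self-dual forms in the $a_j$. Each $w_{\gamma_i}$ is then the sum of $\gamma_i$ and the same form in the $z_j$. These are the K\"ahler forms of a product metric. The group $\SU(2)$ acts on the $a_j$ and on the $z_j$ by the same orthogonal matrices. It therefore fixes $\eta$ and all $w_\gamma$ with $\gamma$ anti-self-dual, and these span the orthogonal complement of the triple. By \eqref{eqn:dual} it fixes $\Omega$. Finally, $G\times\RR_{>0}$ acts transitively on triples, which proves (3).
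\end{proof}

Let $\Pi\subset W_\RR$ be an oriented positive plane. Choose a triple with $\Pi=\langle w_2,w_3\rangle$, and let $T_\Pi$ be $\sT$ with the complex structure for which $w_2+iw_3$ is holomorphic. Then $W\subset H^2(T_\Pi,\QQ)$ is a Hodge substructure whose real $(1,1)$-part is $\Pi^\perp$. The component $C_\Pi$ of the positive cone of $\Pi^\perp$ that contains $w_1$ consists of K\"ahler classes.

For $\xi\in H^2(\sT,\QQ)$ define $\xi_W\in W$ by $\int\xi\Omega w=c\,(\xi_W,w)$ for all $w\in W$. This is a projection onto $W$, and \eqref{eqn:fujiki} gives
\begin{equation}\label{eqn:degree}
\int_\sT\xi\,\omega^3=2c\,(\omega,\omega)(\xi_W,\omega)\qquad\text{for }\omega\in W_\RR.
\end{equation}
If $\xi$ has type $(1,1)$ on $T_\Pi$, then $\xi_W\in\Pi^\perp$, because $\Omega$ has type $(2,2)$.

We now fix the twist and the Chern character
\begin{equation}\label{eqn:u}
b=h-\tfrac12\eta,\qquad \bu=re^{b}\bigl(e^{\eta/2}+e^{-\eta/2}-\alpha-\zeta\bigr).
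\end{equation}
The class $\bu$ has rank $2r$, first Chern class $2rb$ and discriminant $4r^2\Omega$. For $\omega\in C_\Pi$ let $\cM(\Pi,\omega)$ be the moduli space of $\omega$-stable $b$-twisted vector bundles on $T_\Pi$ with Chern character $\bu$.

\subsection{Construction of stable bundles}

Let $\Pi_0=\langle w_{\gamma_2},w_{\gamma_3}\rangle$, $T_0=T_{\Pi_0}$ and $\omega_0=w_{\gamma_1}$. Since $\NS(A)=0$, we have
\begin{equation}\label{eqn:ns}
W\cap\Pi_0^\perp=\QQ\eta.
\end{equation}
In particular $b$-twisted and $h$-twisted sheaves on $T_0$ are the same. By \eqref{eqn:degree} and \eqref{eqn:ns}, all torsion free ones have the same $\omega_0$-slope.

The $a_i$ and the $z_i$ span Hodge substructures of $H^1(T_0,\QQ)$ isomorphic to $H^1(A,\QQ)$ and $H^1(\dB,\QQ)$. The projection $T_0\to A$ is a holomorphic fiber bundle with fiber $\dB$, trivialized over small balls by the coordinates $z_i$. As the $h_{ij}$ are integers, there is a holomorphic isogeny
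\[
\psi\colon B\times\dB\longrightarrow T_0,\qquad\psi^*a_i=x_i,\quad\psi^*z_i=y_i.
\]
The form $\psi^*\omega_0$ is a product K\"ahler form.

Define $m\colon B\times T_0\to B\times A$ by $m(x,a,y)=(x,a+q(x))$. Let $\cQ$ be the line bundle with connection $\cP\otimes L^{-1}$ on $B\times T_0$. The definition of the $z_i$ gives
\begin{equation}\label{eqn:twist}
m^*h+c_1(\cQ)=h+\sum x_iz_i,
\end{equation}
and $\sum x_iz_i$ has type $(1,1)$. With $\pi$ the projection to $T_0$, we therefore obtain a functor
\[
\Phi\colon\Db(B\times A,h)\longrightarrow\Db(T_0,h),\qquad K\longmapsto R\pi_*(m^*K\otimes\cQ)[1].
\]
It is the pullback by the shear $(x,a)\mapsto(x,a+q(x))$, followed by an integral functor relative to $A$. Over a small ball $U\subset A$, the kernel $\cQ$ is the Poincar\'e bundle in the coordinates $(x,z)$, tensored with a twisted line bundle from $B\times U$. Mukai's inversion formula \cite{muk81}, which holds for complex tori \cite[\S2]{bbp}, shows that this relative functor is an equivalence whose inverse has kernel $\cQ^{-1}$, up to shift. Hence $\Phi$ is an equivalence.

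\begin{proposition}\label{prop:stable}
Let $[E]\in N$ and $F=I_p\otimes P$, where $p\in B$ and $P\in\dB$. Then $V=\Phi(F\boxtimes E)$ is a twisted vector bundle with Chern character $\bu$. It is $\omega$-stable for every $\omega\in C_{\Pi_0}$ with $(\eta,\omega)<0$.
\end{proposition}

\begin{proof}
Put $V'=\Phi(\cO_p\boxtimes E)[-1]$ and $V''=\Phi(P\boxtimes E)$. Then $V'$ is the pullback to $T_0$ of a translate of $E$, tensored with a flat line bundle.

To describe $V''$, make the base change $\psi$, with coordinates $(x',y')$ on its source. By \eqref{eqn:twist}, the sheaf to be pushed forward is the pullback of $E_B$ by $x+x'$, tensored with a line bundle of constant curvature and class $\psi^*h+\sum x_iy_i'$. Substitute $x-x'$ for $x$. We find that $\psi^*V''$ is the pullback from $\dB$ of one of the bundles in Lemma \ref{lem:nahm}, tensored with a line bundle of class $\psi^*(h-\eta)$. So $V''$ is a vector bundle, and
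\[
\ch(V')=re^h(1-\alpha),\qquad\ch(V'')=re^{h-\eta}(1-\zeta).
\]
The sequence $0\to F\to P\to\cO_p\to0$ gives an exact sequence
\begin{equation}\label{eqn:ext}
0\longrightarrow V'\longrightarrow V\longrightarrow V''\longrightarrow0.
\end{equation}
Thus $V$ is locally free. Since $\alpha\eta=\zeta\eta=0$, its Chern character is $\bu$.

All three bundles are simple, by the K\"unneth formula and because $\Phi$ is an equivalence. In particular \eqref{eqn:ext} does not split. Up to line bundles, $\psi^*V'$ and $\psi^*V''$ are pullbacks of polystable bundles from the two factors, so they are Hermite--Einstein for $\psi^*\omega_0$. Hence $V'$ and $V''$ are $\omega_0$-polystable, and being simple they are stable. As all sheaves have the same $\omega_0$-slope, neither has a nonzero subsheaf of smaller rank.

Let $0\neq\cG\subsetneq V$ be saturated, hence reflexive. By the last paragraph, either $\cG=V'$, or $\cG$ has rank $r$ and injects into $V''$. In the second case the equality of $\omega_0$-slopes makes $\cG\to V''$ an isomorphism in codimension one, hence an isomorphism. This would split \eqref{eqn:ext}. So $V'$ is the only subsheaf to test. We have $c_1(V')/r-c_1(V)/2r=\eta/2$, which has negative $\omega$-degree by \eqref{eqn:degree}.
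\end{proof}

\subsection{The whole moduli space}

In this subsection $\omega\in C_{\Pi_0}$ satisfies $(\eta,\omega)<0$.

\begin{proposition}\label{prop:all}
Every $[V]\in\cM(\Pi_0,\omega)$ is one of the bundles of Proposition \ref{prop:stable}.
\end{proposition}

\begin{proof}
Let $K=\Phi^{-1}(V)$. By Riemann--Roch,
\begin{equation}\label{eqn:chK}
\ch(K)=(1,0,-1)\boxtimes v.
\end{equation}

\textsc{Step 1. The local form of $K$.} Locally $K$ is a complex of vector bundles $K^{-1}\to K^0\to K^1$. In the sheared coordinates, its fiber at $(x,a)$ computes $H^{*+1}(\dB,V_a\otimes\cP_x^{-1})$, where $V_a$ is the restriction of $V$ to the fiber of $T_0\to A$. Since $\NS(\dB)=0$, the bundle $V_a$ is semistable of degree zero. A line bundle with a nonzero map to or from $V_a$ is the double dual of a Jordan--H\"older factor, so there are finitely many of them. Hence $K$ is a vector bundle in degree zero outside an analytic set $Z$ of dimension at most two.

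It follows that $\cH^{-1}(K)=0$. The cokernel $C$ of $K^{-1}\to K^0$ has projective dimension at most one and is locally free in codimension one. So $C$ is torsion free and has depth at least three at every point. Therefore $\cH^0(K)=\ker(C\to K^1)$ is torsion free and has depth at least two at every point.

\textsc{Step 2. Restriction to slices.} Let $S\subset B$ be the finite set of points $x$ with $\{x\}\times A\subset Z$, and put $B^\circ=B\setminus S$. For $x\in B^\circ$, the set $Z$ meets $\{x\}\times A$ in finitely many points, since $A$ has no curves. The argument of Step 1 applies to the derived restriction $K_x$. It shows that $\cH^{-1}(K_x)=0$, that $\cH^0(K_x)$ is torsion free, and that $\cH^1(K_x)$ has finite length $k$. By \eqref{eqn:chK},
\[
\ch\cH^0(K_x)=(r,(n+1)H,1+k).
\]
Lemma \ref{lem:surface} gives $k=0$ and $[K_x]\in N$. Thus $K$ is a vector bundle on $B^\circ\times A$, and it defines a holomorphic map $f\colon B^\circ\to N$.

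\textsc{Step 3. The map $f$ is constant.} By \eqref{eqn:chK}, the class $c_1(K)$ is pulled back from $A$, and $\Delta(K)$ has no component in $H^2(B)\otimes H^2(A)$. By Theorem \ref{thm:verb}(3), the pullback under $f$ of the K\"ahler form of $N$ is exact. It is a semipositive $(1,1)$-form on $B^\circ$, so it extends across the finite set $S$ as a closed positive current \cite{harvey}. The class of this current is zero, because $H^2(B,\RR)\to H^2(B^\circ,\RR)$ is injective. A positive exact current on a compact K\"ahler manifold vanishes. Hence $f$ is constant, with value $[E]$ say.

\textsc{Step 4. The remaining slices.} Let $P$ be the double dual of the direct image of $E^\vee\otimes\cH^0(K)$ on $B$. It is a line bundle, and $P\in\dB$ because $\NS(B)=0$. We have $K\cong P\boxtimes E$ on $B^\circ\times A$, so $\cH^0(K)^{\vee\vee}\cong P\boxtimes E$. The quotient $Q=(P\boxtimes E)/\cH^0(K)$ is supported on $S\times A$. By the depth bound of Step 1 it has no nonzero subsheaf of finite length.

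Suppose that $Q=0$. The natural morphism $\cH^0(K)\to K$ then gives a nonzero morphism $V''=\Phi(P\boxtimes E)\to V$. We saw that $V''$ has no nonzero subsheaf of smaller rank, so this morphism is injective. But $V''$ has larger $\omega$-slope than $V$, which contradicts stability.

So $Q\neq0$. Its support is not finite, and hence contains $\{p\}\times A$ for some $p$. The restriction of $Q$ to this slice is a quotient of $E$ of positive rank, and equals $E$ by Lemma \ref{lem:surface}. Let $Q'$ be the kernel of the resulting surjection $Q\to\cO_p\boxtimes E$. By \eqref{eqn:chK} we have $\ch(Q'\oplus\cH^1(K))=0$. A nonzero sheaf on a compact K\"ahler manifold has nonzero Chern character, so $Q'=\cH^1(K)=0$. We conclude that $K\cong(I_p\otimes P)\boxtimes E$.
\end{proof}

\begin{theorem}\label{thm:special}
The functor $\Phi$ induces an isomorphism $B\times\dB\times N\cong\cM(\Pi_0,\omega)$. In particular $\cM(\Pi_0,\omega)$ is smooth, compact and connected of dimension $2n+8$, and its Albanese fibers are of Kummer type of dimension $2n$.
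\end{theorem}

\begin{proof}
Local universal families on $N$ show that the classifying map is holomorphic. It is surjective by Proposition \ref{prop:all}, and injective because $\Phi$ is an equivalence. For $V=\Phi(F\boxtimes E)$ the space
\[
\Ext^1(V,V)\cong\Ext^1(F,F)\oplus\Ext^1(E,E)
\]
has dimension $4+(2n+4)$. So the target is locally an analytic subspace of an open set in $\CC^{2n+8}$. It contains the injective image of a manifold of that dimension, which is open. Hence the target is smooth, and the holomorphic bijection is an isomorphism.
\end{proof}

\section{Deformations of the Moduli Space}

\subsection{Change of K\"ahler class}

By \eqref{eqn:degree}, slopes depend linearly on $\omega\in C_\Pi$ up to a positive factor. This leads to a chamber structure like the one for O'Grady's modular sheaves \cite{og-mod}. Let $W_\ZZ\subset W$ be the image of $H^2(\sT,\ZZ)$ under $\xi\mapsto\xi_W$. A \emph{wall} in $C_\Pi$ is a hyperplane $\lambda^\perp$ with
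\[
\lambda\in W_\ZZ\cap\Pi^\perp,\qquad-6r^4\leqslant(\lambda,\lambda)<0.
\]
Since $W_\ZZ$ is a lattice and $\Pi^\perp$ has signature $(1,4)$, the walls are locally finite in $C_\Pi$.

\begin{lemma}\label{lem:walls}
If $\omega,\omega'\in C_\Pi$ lie in the same connected component of the complement of the walls, then $\cM(\Pi,\omega)=\cM(\Pi,\omega')$.
\end{lemma}

\begin{proof}
Suppose that $V$ is stable for $\omega$ and not for $\omega'$. Stability of a bundle is open in the K\"ahler class \cite{lt}, so $V$ is strictly semistable for some $\tau$ on the segment from $\omega$ to $\omega'$. Choose a saturated subsheaf $\cG$ of the same $\tau$-slope, of rank $0<k<2r$. Put $\xi=2r\,c_1(\cG)-k\,c_1(V)$ and $\lambda=\xi_W$. Then $\xi$ is an integral $(1,1)$-class, $(\lambda,\tau)=0$ and $(\lambda,\omega)<0$. Hence $(\lambda,\lambda)<0$. The Bogomolov inequalities for $\cG$ and $V/\cG$ give
\[
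-\int\xi^2\tau^2\leqslant k(2r-k)\int\Delta(V)\tau^2\leqslant4r^4c\,(\tau,\tau).
\]
Polarizing \eqref{eqn:fujiki} gives $3\lambda\tau^2=2(\tau,\tau)\Omega\lambda$. So $\lambda$ and $\xi-\lambda$ are orthogonal primitive $(1,1)$-classes, and the Hodge--Riemann relations yield
\[
-\int\xi^2\tau^2\geqslant-\int\lambda^2\tau^2=-\tfrac23c\,(\tau,\tau)(\lambda,\lambda).
\]
Thus $\tau$ lies on a wall. This is impossible, as the components of the complement are convex.
\end{proof}

\subsection{Twistor deformations}

Call a subspace $U\subset W_\RR$ \emph{generic} if $U^\perp\cap W=0$. If $\Pi$ is a generic plane, then $C_\Pi$ has no walls. The following connectedness statement is standard.

\begin{lemma}\label{lem:chain}
Any two generic positive $3$-spaces in $W_\RR$ are joined by a finite chain of positive $3$-spaces in which consecutive members share a generic plane.
\end{lemma}

\begin{proof}
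The manifold of positive $3$-spaces is connected, and the generic ones are dense in it. Cover it by open sets of the form $\{\langle u_1,u_2,u_3\rangle\mid u_i\in U_i\}$, with small open sets $U_i\subset W_\RR$. It suffices to join two generic spaces in one such set. A very general vector of a generic space spans a generic line. So both spaces have bases of such vectors, with the $i$-th vector in $U_i$. Now exchange the basis vectors one at a time.
\end{proof}

A positive $3$-space $\Sigma$ determines a flat hyperk\"ahler metric on $\sT$ up to scale. By Lemma \ref{lem:spin}(3), Theorem \ref{thm:verb} applies to $\bu$. The spaces $\cM(\Pi,\omega)$ with $\Pi\oplus\RR\omega=\Sigma$ therefore have a common underlying space $\cM_\Sigma$. We call $\Sigma$ \emph{good} if these moduli spaces are smooth, compact and connected of dimension $2n+8$, with Albanese fiber $X_\Sigma$ of Kummer type of dimension $2n$. For good $\Sigma$ define
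\[
\theta_\Sigma\colon W\longrightarrow H^2(X_\Sigma,\QQ),\qquad w\longmapsto\Bigl(\int_\sT\Delta(\cV)\,\Omega w\Bigr)\Big|_{X_\Sigma}.
\]
This map depends only on the topological type of the universal endomorphism bundle. The determinant is constant on $X_\Sigma$, which is compact and simply connected. So Theorem \ref{thm:verb}(3) and \eqref{eqn:fujiki} give the following property.
\begin{itemize}
\item[$(\ast)$] Up to a common positive factor, $\theta_\Sigma$ maps each triple in $\Sigma$ to the corresponding three K\"ahler classes of the $L^2$ metric on $X_\Sigma$.
\end{itemize}

Fix $\omega\in C_{\Pi_0}$ with $(\eta,\omega)<0$, and put $\Sigma_0=\Pi_0\oplus\RR\omega$. This space is generic by \eqref{eqn:ns}, and good by Theorems \ref{thm:special} and \ref{thm:verb}.

\begin{proposition}\label{prop:transport}
Every generic positive $3$-space $\Sigma$ is good, and there is a parallel transport operator $g_\Sigma\colon H^2(X_{\Sigma_0},\ZZ)\to H^2(X_\Sigma,\ZZ)$ with $\theta_\Sigma=g_\Sigma\circ\theta_{\Sigma_0}$. The map $\theta_{\Sigma_0}$ is an isomorphism. It identifies the Beauville--Bogomolov form with a positive multiple of the form on $W$.
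\end{proposition}

\begin{proof}
Suppose that $\Sigma$ is good and shares a generic plane $\Pi$ with $\Sigma'$. Orient $\Pi$, and write $\Sigma=\Pi\oplus\RR\tau$ and $\Sigma'=\Pi\oplus\RR\tau'$ with $\tau,\tau'\in C_\Pi$. By Lemma \ref{lem:walls} we have $\cM(\Pi,\tau)=\cM(\Pi,\tau')$, with the same Albanese map and the same universal endomorphism bundle. By Theorem \ref{thm:verb}, $\Sigma'$ is good. The twistor families of $X_\Sigma$ and $X_{\Sigma'}$ have a fiber in common, and $\theta_\Sigma=\theta_{\Sigma'}$ on that fiber. The first assertion now follows from Lemma \ref{lem:chain}.

Let $\beta$ be the pullback of the Beauville--Bogomolov form by $\theta_{\Sigma_0}$. The three K\"ahler classes of a hyperk\"ahler metric are orthogonal and have equal positive squares. By $(\ast)$, the form $\beta$ is therefore a positive multiple of $(\ ,\ )$ on each generic $\Sigma$. The multiple is constant along chains, so it does not depend on $\Sigma$. By density the two forms are proportional on $W$. Hence $\theta_{\Sigma_0}$ is injective, and it is bijective since $b_2(X_{\Sigma_0})=7$.
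\end{proof}

\subsection{The intermediate Jacobian}

Let $X$ be any manifold of Kummer type of dimension $2n$, with symplectic form $\sigma$. Choose a parallel transport operator $g_X\colon H^2(X,\ZZ)\to H^2(X_{\Sigma_0},\ZZ)$ and put
\[
\iota=\theta_{\Sigma_0}^{-1}\circ g_X,\qquad\Pi=\iota\langle\operatorname{Re}\sigma,\operatorname{Im}\sigma\rangle,\qquad T=T_\Pi.
\]
Then $\iota$ is an isomorphism of Hodge structures from $H^2(X,\QQ)$ onto $W\subset H^2(T,\QQ)$. Parallel transport preserves the natural orientation of positive $3$-spaces. Together with $(\ast)$, this shows that $\iota$ maps the K\"ahler cone of $X$ into $C_\Pi$.

The next lemma is a version of results in \cite{og-tori,mar-mon}. We include a proof for our choice of $T$.

\begin{lemma}\label{lem:jacobian}
The torus $T$ is isogenous to $J^3(X)$.
\end{lemma}

\begin{proof}
The Lie algebra $\mathfrak{so}(H^2(X,\QQ))\cong\mathfrak{so}(W)$ acts on $H^*(X,\QQ)$ preserving degrees, and a real element of it acts on $H^{p,q}(X)$ by $i(p-q)$ \cite[\S4]{ll}. This element is invertible on the eight-dimensional space $H^3(X,\RR)$. So $H^3(X,\QQ)$ has no zero weight, and must be a spin representation.

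The same holds for $H^1(T,\QQ)$ by Lemma \ref{lem:spin}. The complex structure of $T$ is a multiple of $J_{w_2}J_{w_3}$, where $w_2,w_3$ is an orthogonal basis of $\Pi$, so it too is given by an element of $\mathfrak{so}(W_\RR)$. The two elements define the same Hodge structure on $W$ and therefore coincide. Rational representations that are isomorphic over $\CC$ are isomorphic over $\QQ$, and the spin representation is self-dual. Hence $H^3(X,\QQ)$ and $H_1(T,\QQ)$ are isomorphic Hodge structures up to a Tate twist.
\end{proof}

\subsection{The Albanese fiber of the moduli space}

We keep $X$, $\iota$, $\Pi$ and $T$ as above. The class $\bu$ is given by \eqref{eqn:u} and has rank $2r=2(n+1)(2n+1)$.

\begin{theorem}\label{thm:main}
Let $\omega$ be a K\"ahler class on $X$ such that $\iota(\omega)$ lies on no wall. Then $\cM(\Pi,\iota(\omega))$ is smooth, compact and connected of dimension $2n+8$. Its Albanese map is a holomorphic fiber bundle with fiber $X$. The $L^2$ metric restricts to a constant multiple of the Ricci-flat metric of $X$ in the class $\omega$.

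If $X$ is projective, then $T$ is an abelian fourfold of Weil type and $\omega$ can be chosen ample.
\end{theorem}

\begin{proof}
Assume first that $\omega$ is orthogonal to no nonzero class of $\NS(X)$. Then $\Sigma=\Pi\oplus\RR\iota(\omega)$ is generic, hence good by Proposition \ref{prop:transport}. Let $X'$ be the Albanese fiber of $\cM(\Pi,\iota(\omega))$. The map
\[
g_\Sigma\circ g_X=\theta_\Sigma\circ\iota\colon H^2(X,\ZZ)\longrightarrow H^2(X',\ZZ)
\]
is a parallel transport operator. By $(\ast)$ it preserves the Hodge structures and sends $\omega$ to a K\"ahler class. The Torelli theorem \cite{verb-tor}, in the form \cite[Theorem 1.3]{mar-sur}, states that such an operator is induced by an isomorphism. So $X\cong X'$, and under this isomorphism $\theta_\Sigma\circ\iota$ is the identity.

For arbitrary $\omega$ off the walls, choose a K\"ahler class $\omega'$ as in the first case, close enough to $\omega$ that Lemma \ref{lem:walls} gives $\cM(\Pi,\iota(\omega))=\cM(\Pi,\iota(\omega'))$. This proves the assertions about the moduli space and its Albanese map. The space $\Pi\oplus\RR\iota(\omega)$ is then good by Theorem \ref{thm:verb}, with the same map $\theta$ as for $\omega'$. Its $L^2$ metric restricts to a hyperk\"ahler metric on $X$, whose class is a positive multiple of $\omega$ by $(\ast)$. The statement on metrics follows from the uniqueness of the Ricci-flat metric in a K\"ahler class.

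Finally let $X$ be projective. The walls are locally finite, and none contains $\iota(\NS(X)_\RR)$, so some ample class $\omega$ avoids them. Then $\iota(\omega)$ is a rational K\"ahler class, and $T$ is an abelian fourfold. It is of Weil type by Lemma \ref{lem:jacobian}, since $J^3(X)$ is of Weil type \cite{og-tori}.
\end{proof}

\begin{corollary}\label{cor:families}
Let $(X,D)$ be a polarized manifold of Kummer type, with universal local deformation $(X_t,D_t)$ over a four-dimensional base. There is a family $T_t$ of polarized abelian fourfolds of Weil type over the same base with the following property. For $t$ outside a locally finite union of divisors, $X_t$ is the Albanese fiber of the moduli space of twisted bundles on $T_t$ with Chern character $\bu$ that are stable for the polarization of $T_t$. For the remaining $t$ the same holds after a small change of this polarization.
\end{corollary}

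\begin{proof}
Keep $\iota$ constant under parallel transport, and let $\Pi_t$ be the image of the period plane of $X_t$. The tori $T_t=T_{\Pi_t}$ vary holomorphically, since their Hodge filtrations are the kernels of $J_{\iota(\sigma_t)}$. They are polarized by a multiple of $\iota(D)$. This class lies on a wall only if $\Pi_t$ is orthogonal to some $\lambda\in W_\ZZ\cap\iota(D)^\perp$ with $-6r^4\leqslant(\lambda,\lambda)<0$. These conditions define a locally finite union of divisors. Now apply Theorem \ref{thm:main}.
\end{proof}

\end{document}
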